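\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\DT}{\mathcal{DT}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Balanced colorings of points with respect to\\ homothets of a convex polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ackerman, Keszegh and Vizer proved that a finite planar point set can be $2$-colored so that no axis-parallel square with many points is monochromatic. We show that the colors can be made almost equally frequent, for homothets of any convex polygon and for any number $k$ of colors. In every homothet with $N\ge Ck\eps^{-1}\log^{3/2}(1/\eps)$ points, each color appears $(1\pm\eps)N/k$ times, where $C$ depends only on the polygon. The dependence on $\eps$ is optimal already for two colors, and polygons are the only convex bodies for which such a threshold exists.

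keywords: geometric hypergraph coloring, discrepancy, self-coverability
\end{abstract}

\section{Introduction}

We study how evenly colors can be distributed over a planar point set, when evenness is tested on the homothets of a fixed shape. A \emph{homothet} of $P\subset\mathbb R^2$ is a set $\lambda P+w$ with $\lambda>0$. Its \emph{trace} on a finite set $S$ is its intersection with $S$. Given a $k$-coloring of $S$, a trace with $N$ points is \emph{$\eps$-balanced} if each color appears in it between $(1-\eps)N/k$ and $(1+\eps)N/k$ times.

\begin{problem}\label{prob}
Let $P$ be a planar convex body.
\begin{enumerate}
\item[(i)] Is there an $m$ such that every finite set has a $2$-coloring in which all traces with at least $m$ points contain both colors?
\item[(ii)] What is the least $m=m_P(k,\eps)$, if there is one, such that every finite set has a $k$-coloring in which all traces with at least $m$ points are $\eps$-balanced?
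\end{enumerate}
\end{problem}

Part (i) grew out of the study of cover-decomposability; see the survey~\cite{survey}. Keszegh and P\'alv\"olgyi answered it positively for triangles~\cite{KPoct,KPmore}. Ackerman, Keszegh and Vizer~\cite{AKV} did so for parallelograms, with $m=215$, and asked about other convex polygons. For these, Keszegh and P\'alv\"olgyi~\cite{KPproper} showed that three colors suffice to avoid large monochromatic traces. The answer is negative for disks~\cite{PTT}, and for every body that is strictly convex near some boundary point~\cite{DP}. All of $k$ colors can be made to appear in every trace with $O(k^{4.09})$ points for triangles~\cite{KPself,KPmore}, and with $O(k^{8.75})$ points for parallelograms~\cite{AKV}.

These results do not make the colors nearly equally frequent. Weaker forms of balance, up to a constant ratio, have been studied through shallow hitting sets~\cite{KPabstract,PU}. Discrepancy theory gives near equality, but with an error that grows with $|S|$. For homothets of a convex polygon Nikolov~\cite{Nik} obtained the error $O(\log^{3/2}|S|)$, and Wei~\cite{Wei} recently proved a matching lower bound for quadrants. The size-sensitive bounds of Ezra~\cite{Ezra} also depend on $|S|$. Our main result answers Problem~\ref{prob}(ii), and hence also (i), for every convex polygon.

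\begin{theorem}\label{thm:main}
For every (open or closed) convex polygon $P$ there is a constant $C$ such that, for all $k\ge2$ and $0<\eps\le1/2$,
\[
m_P(k,\eps)\le C\,\frac k\eps\,\log^{3/2}\frac1\eps .
\]
\end{theorem}

We deduce it from the following theorem, which replaces the size of $S$ in Nikolov's bound by the size of the traces of interest. For $\chi\colon S\to\{-1,1\}$ we write $\chi(X)=\sum_{p\in X}\chi(p)$.

\begin{theorem}\label{thm:disc}
For every (open or closed) convex polygon $P$ there is a constant $C$ such that the following holds. For every integer $t\ge2$, every finite set $S\subset\mathbb R^2$ has a coloring $\chi\colon S\to\{-1,1\}$ with
\[
|\chi(Q\cap S)|\le C\Bigl(1+\frac{|Q\cap S|}{t}\Bigr)\log^{3/2}t
\]
for every homothet $Q$ of $P$. For fixed $P$ and $t$, it can be found in polynomial time.
\end{theorem}

One might hope for a better dependence on $\eps$, for more general shapes, or for one coloring that serves all $\eps$ at once. Each of these hopes fails.

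\begin{theorem}\label{thm:sharp}
Let $P$ be a planar convex body.
\begin{enumerate}
\item[(i)] If $P$ is a polygon, then $m_P(2,\eps)=\Theta(\eps^{-1}\log^{3/2}(1/\eps))$.
\item[(ii)] If $P$ is not a polygon, then Problem~\ref{prob}(i) has a negative answer.
\item[(iii)] If $P$ is a polygon with a side parallel to no other side, and $g(N)=o(N)$, then some finite set $S$ has no $2$-coloring $\chi$ with $|\chi(Q\cap S)|\le g(|Q\cap S|)$ for all homothets $Q$.
\end{enumerate}
\end{theorem}

The lower bound in (i) is a direct consequence of Wei's preprint, which is used nowhere else.

The difficulty in Theorem~\ref{thm:disc} is that a point can lie in arbitrarily many small traces. For example, the root-to-leaf paths of any tree can all be traces. We show that such trees are essentially the only difficulty: every small trace is the union of a few local pieces and a few paths in one fixed forest of point sets. We color locally by Nikolov's theorem, and then recolor a sparse set so that errors cancel along the paths. The use of Delaunay graphs, self-coverability and a recoloring step follows~\cite{AKV}.

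Section~\ref{sec:prelim} collects tools and derives Theorem~\ref{thm:main} from Theorem~\ref{thm:disc}. Theorems~\ref{thm:disc} and~\ref{thm:sharp} are proved in Section~\ref{sec:alg}. Section~\ref{sec:discussion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Fix a convex $n$-gon $P$. Homothets are homothets of $P$, implied constants depend only on $P$, and logarithms are base $2$. Every trace is cut out by a homothet with no point of $S$ on its boundary, so it survives a small perturbation of $S$. We may therefore assume that $P$ is closed and that $S$ is in \emph{very general position}: no four points lie on the boundary of a homothet, and no two span a line parallel to a side or a diagonal of $P$.

Theorem~\ref{thm:disc} is trivial for $t<6$, so fix $t\ge6$. A homothet is \emph{light} if it contains at most $t$ points of $S$. Two points of $S$ are \emph{neighbors} if some light homothet contains both. This defines a graph $G$ on $S$.

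We will use twice the standard fact that a digraph with $v$ vertices and out-degrees at most $a$ has an independent set of size at least $v/(2a+1)$.

\subsection{Generalized Delaunay triangulations}

For $X\subseteq S$, let $\DT(X)$ be the graph whose edges are the two-point traces on $X$.

\begin{lemma}[{\cite[Lemmas 2.2 and 2.4]{AKV}}]\label{lem:DT}
The graph $\DT(X)$ is planar, and every nonempty trace on $X$ induces a connected subgraph of it.
\end{lemma}

A \emph{tripod} is a pair of disjoint triples $B=\{p_1,p_2,p_3\}$ and $Y=\{q_1,q_2,q_3\}$ in $S$ with the following properties. Some light homothet contains $Y$ and misses $B$. For each $a$, some light homothet contains $p_a$ and $q_a$ and no other point of $B$.

\begin{lemma}\label{lem:sparse}
There is $d=O(t^6)$ such that, for every $A\subseteq S$, each of the following has at most $d|A|$ members:
\begin{enumerate}
\item[(a)] the edge set of $G[A]$;
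\item[(b)] any set of non-adjacent pairs in $A$ to which distinct common neighbors outside $A$ can be assigned;
\item[(c)] any family of tripods $(B,Y)$ with $B\subseteq A$ whose sets $Y$ are disjoint from $A$ and from each other.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the sampling method of Clarkson and Shor~\cite{CS}. Each member is witnessed by at most six points and at most four light homothets. Put each point of $S$ into $X$ independently with probability $1/t$. A member \emph{survives} if $X$ contains its witnessing points and no other point of its witnessing homothets. This has probability at least $t^{-6}(1-1/t)^{4t}\ge t^{-6}/256$. So it suffices to show that at most $3|A|$ members survive.

In (a) the survivors are edges of $\DT(X)$. In (b) they form a graph on $A$ that has a subdivision in $\DT(X)$. Both graphs are planar. In (c) each surviving $Y$ is connected in $\DT(X)$ and is joined to all three points of its $B$. If $M$ tripods survive, contracting their sets $Y$ gives a bipartite planar graph with $M+|A|$ vertices and $3M$ edges. Hence $M\le2|A|$.
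\end{proof}

\begin{lemma}\label{lem:blocks}
If $L\subseteq S$ and $G[L]$ has maximum degree at most $T\ge1$, then $L$ can be partitioned into \emph{blocks} of size $O(tT^2)$ so that every light homothet meets at most four blocks.
\end{lemma}

\begin{proof}
We use two known results. A planar graph of radius $r$ has treewidth at most $3r+1$~\cite{RS}. A graph of treewidth at most $w\ge1$ and maximum degree at most $T$ has a $2$-coloring whose monochromatic components have $O(wT)$ vertices~\cite{ADOV}.

Let $H$ be the planar graph formed by the common edges of $\DT(L)$ and $G$. Let $U(v)$ be the closed neighborhood of $v$ in $G[L]$. By Lemma~\ref{lem:DT}, every point of $U(v)$ is joined to $v$ in $H[U(v)]$ by a path of length less than $t$.

We may assume that $G[L]$ is connected. Let $V_j$ be the set of points at distance $j$ in $G[L]$ from a fixed point. By induction on $j$, the graph $H[V_0\cup\dots\cup V_j]$ is connected. In $H[V_0\cup\dots\cup V_{j+1}]$, contract $V_0\cup\dots\cup V_{j-2}$ to one vertex if $j\ge2$. The result is planar and has radius at most $3t$. So $H[V_{j-1}\cup V_j\cup V_{j+1}]$ has a tree decomposition of width $O(t)$.

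Replace each bag by the set of those $v\in V_j$ for which $U(v)$ meets the bag. As $H[U(v)]$ is connected, this gives a tree decomposition of $G[V_j]$ of width $O(tT)$. Take as blocks the monochromatic components provided by~\cite{ADOV} in each $G[V_j]$. A clique of $G[L]$ meets at most two sets $V_j$, and at most two blocks in each.
\end{proof}

\subsection{Self-coverability, discrepancy and $k$-colorings}

\begin{lemma}[{\cite[Theorem 2]{Nik}}]\label{lem:Nik}
Every set $X$ of $N\ge2$ points has a coloring $\chi\colon X\to\{-1,1\}$ with $|\chi(Q\cap X)|=O(\log^{3/2}N)$ for all homothets $Q$.
\end{lemma}

\begin{lemma}\label{lem:cover}
Every trace $Q\cap S$ with $N$ points is the union of $O(1+N/t)$ traces of light homothets.
\end{lemma}

\begin{proof}
Assume $N>t$. The traces can be realized by pseudo-disks~\cite{AKV}, and pseudo-disks admit $\eta$-nets of size $O(1/\eta)$~\cite{MSW,PR}. So some $Y\subseteq Q\cap S$ of size $O(N/t)$ meets every homothet that contains at least $t/2$ points of $Q\cap S$. By the self-coverability theorem~\cite[Theorem 3]{KPself}, $Q$ is the union of $O(|Y|)$ homothets with no point of $Y$ in their interiors. Each of them has fewer than $t/2$ points of $S$ in its interior and at most three on its boundary, so it is light.
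\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:disc}]
For every finite set $X$, every $\alpha\in[0,1]$ and every integer $\tau\ge2$, there is $X'\subseteq X$ such that all homothets $Q$ satisfy
\begin{equation}\label{eq:alpha}
\bigl||Q\cap X'|-\alpha|Q\cap X|\bigr|\le C(1+|Q\cap X|/\tau)\log^{3/2}\tau .
\end{equation}
This follows by the rounding argument of~\cite{LSV}. By continuity we may take $\alpha$ dyadic. Give every point weight $\alpha$. If all weights are multiples of $2^{-j}$ with $j\ge1$, apply Theorem~\ref{thm:disc} to the points whose weights are odd multiples, and add $2^{-j}\chi$ to their weights. In the end all weights are $0$ or $1$, and $\sum_j2^{-j}\le1$ gives~\eqref{eq:alpha}.

Now split recursively, as in~\cite{DS}. Let $s\ge2$ be an integer. A set $X$ that is to receive $k'\ge2$ colors is split by~\eqref{eq:alpha}, with $\tau=k's$ and $\alpha=\lfloor k'/2\rfloor/k'$, into sets that are to receive $\lfloor k'/2\rfloor$ and $\lceil k'/2\rceil$ colors. Fix $Q$ and put $N=|Q\cap S|$. On passing from $X$ to either part, the quantity $s+|Q\cap X|/k'$ changes by a relative amount of at most $3C\log^{3/2}(k's)/(k's)$.

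The value of $k'$ drops by a factor of at least $3/2$ in each step. So along any branch these amounts sum to at most $\eta=O(s^{-1}\log^{3/2}s)$. Choose $s=O(\eps^{-1}\log^{3/2}(1/\eps))$ with $\eta\le\eps/4$. The number of points of any color in $Q$ then differs from $N/k$ by at most $(e^\eta-1)(s+N/k)$. This is at most $\eps N/k$ when $N\ge ks$.
\end{proof}

\subsection{Wedges and windows}

Replacing a polygon locally by its wedges is a classical device for translates~\cite{Pach,PT}. We need a version that handles all scales at once.

Let $f_1,\dots,f_n$ be the linear functions given by the outer unit normals of $P$, in cyclic order. Put $W_i=\{f_i\le0,\ f_{i+1}\le0\}$, and write $a\le_i b$ if $a-b\in W_i$. For a homothet $Q$, let $W_i(Q)\supseteq Q$ be the translate of $W_i$ whose apex is the corresponding vertex of $Q$. A translate of $W_i$ that contains $b$ contains every $a\le_ib$.

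\begin{lemma}\label{lem:wedges}
\begin{enumerate}
\item[(a)] Let $W$ be a translate of $W_i$, and let $q\le_i z\in W$. Suppose that $a,b\notin W$ satisfy $f_i(a)<f_i(q)$ and $f_{i+1}(b)<f_{i+1}(q)$. Then every homothet containing $a,b,q$ contains $z$.
\item[(b)] If $i\ne j$ and $W_i\cap W_j\ne\{0\}$, then $W_i\cup W_j\supseteq\{f_l\le0\}$ for some $l$.
\item[(c)] If $W_i\cap W_j=\{0\}$, then $W_i\cup(-W_j)$ is a convex cone.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $f_i(a)<f_i(z)$, and so $f_{i+1}(a)>f_{i+1}(z)$ because $a\notin W$. The reverse inequalities hold for $b$. Every $f_l$ equals $\alpha f_i+\beta f_{i+1}$ with $\alpha,\beta$ not both positive, since $f_i$ and $f_{i+1}$ are consecutive. According to the signs of $\alpha$ and $\beta$, the value $f_l(z)$ is at most one of $f_l(q),f_l(a),f_l(b)$.

(b) The four normals lie in a closed half-circle. After possibly swapping $i$ and $j$, they appear there in the order $i,i+1,j,j+1$, where the middle two may coincide. So $f_j$ and $f_{j+1}$ have the form $\alpha f_i+\beta f_{i+1}$ with $\alpha\le0\le\beta$. Hence a point with $f_{i+1}\le0$ lies in $W_i$ if $f_i\le0$, and in $W_j$ otherwise.

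(c) The sectors $W_i$ and $-W_j$ both contain the vector from the $i$th to the $j$th vertex of $P$, so their union is a sector. If its angle were at least $\pi$, it would contain two opposite nonzero vectors, necessarily $v\in W_i$ and $-v\in-W_j$. Then $v\in W_i\cap W_j$.
\end{proof}

\begin{lemma}\label{lem:windows}
For every $p\in S$ there are a set $E(p)\subseteq S$ of size $O(t)$ and a family $\Sigma(p)$ of $O(1)$ homothets, called \emph{windows}, with the following property. If a light homothet $Q$ contains $p$ and a point $q\in S\setminus E(p)$, then there are $\sigma\in\Sigma(p)$ and $i$ such that $q\in\sigma$ and
\begin{equation}\label{eq:window}
S\cap\sigma\cap W_i(Q)\subseteq Q\cup E(p).
\end{equation}
\end{lemma}

\begin{proof}
By compactness there is $\delta=\delta(P)>0$ such that, within distance $\delta\diam Q$ of any of its points, a homothet $Q$ coincides with some $W_i(Q)$. Given $\lambda>0$, cover the disk of radius $2\lambda$ about $p$ by $O(1)$ homothets of diameter $\delta\lambda$. These serve as windows for all pairs $(Q,q)$ with $\lambda\le|pq|\le2\lambda$, since then $\diam Q\ge\lambda$. Thus $O(1)$ windows serve any range of distances $|pq|$ whose endpoints have bounded ratio.

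Put $p$ into $E(p)$. The lines through $p$ parallel to the sides of $P$ cut the plane into at most $2n$ open cones, which we treat separately. Add to $E(p)$ the $t+1$ points of $S$ in the cone nearest to $p$. If there are fewer, add them all, and the cone is finished. Otherwise let $r$ be their largest distance from $p$. Let $c=c(P)$ be a large constant, and serve the distances in $[r,cr]$ as above.

Consider a pair $(Q,q)$ with $q$ in the cone and $|pq|>cr$. Being light, $Q$ misses one of the $t+1$ nearest points, say $w$. So $f_l(w)>\max_Qf_l\ge f_l(p)$ for some $l$. Then $f_l>f_l(p)$ on the whole cone, and
\[
f_l(p)<f_l(q)\le\max_Qf_l\le f_l(p)+r .
\]
Choose orthonormal coordinates $(x,y)$ with origin $p$ such that $y=f_l-f_l(p)$ and $x(q)>0$. There are at most $2n$ such coordinate systems, and again we treat them separately. Every pair belonging to our system has $x(q)\ge(c-1)r$. Let $\rho$ be the largest value of $x(q)$ among these pairs, attained with the homothet $Q^*$. Add $Q^*\cap S$ to $E(p)$, and serve the distances in $[\rho/2,2\rho]$. We show that one more window serves all pairs with $x(q)<\rho/2$.

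Let $P[a,b;h]$ be the homothet with top side $[a,b]\times\{h\}$, or a single point if $a=b$. There is a constant $\kappa=\kappa(P)$ with the following two properties.
\begin{enumerate}
\item[($\alpha$)] Points of $P[a,b;h]$ with $y\ge h-r$ satisfy $a-\kappa r\le x\le b+\kappa r$. The second inequality also holds for points with $y\ge h-r$ in the wedge at $(b,h)$.
\item[($\beta$)] If $a+\kappa r\le a'\le b'\le b-\kappa r$ and $|h-h'|\le r$, then $P[a',b';h']\cap\{y\le h\}\subseteq P[a,b;h]$.
\end{enumerate}
Property ($\alpha$) holds because the sides adjacent to the top side are not horizontal. For ($\beta$), changing $h'$ to $h$ moves each side line by at most $r$. Moving one endpoint of the top side outwards is a dilation about the other endpoint, and it pushes every side line not through that other endpoint outwards at a fixed positive rate. Only the top line passes through both endpoints.

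Take $\sigma=P[3\kappa r,\rho-2\kappa r;r]$. If $x(q)<\rho/2$, then $q\in\sigma$ by ($\beta$), as $c$ is large. Write $Q=P[a,b;h]$, so that $0\le h\le r$. By ($\alpha$) we have $a\le\kappa r$ and $b\ge x(q)-\kappa r$. The same bounds for $Q^*$, together with ($\beta$), give $\sigma\cap\{y\le0\}\subseteq Q^*$.

Finally, let $W$ be the wedge of $Q$ at $(b,h)$, and let $z\in\sigma\cap W$ have $y(z)>0$. By ($\alpha$), $2\kappa r\le x(z)\le b+\kappa r$. If $x(z)\le b-\kappa r$, then $z\in Q$ by ($\beta$). Otherwise $z$ is within distance $(\kappa+1)r\le\delta cr\le\delta\diam Q$ of the apex of $W$, so again $z\in Q$. This proves~\eqref{eq:window}.
\end{proof}

\section{A balanced $2$-coloring algorithm}\label{sec:alg}

Theorem~\ref{thm:disc} rests on a structural statement about light homothets, which uses the following terms.

\begin{definition}[Layer systems]
Suppose that each point of a set $S'\subseteq S$ has an integer \emph{rank}. A \emph{slice} is a nonempty set of points of $S'$ of equal rank that lie in one light homothet. A \emph{layer system} on $S'$ consists of the ranks and a family of slices, called \emph{inner layers}, where each inner layer $A$ is assigned a slice $A^+$ of higher rank, its \emph{parent}.

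A \emph{class} is the union of all inner layers with a given rank and a given parent. A \emph{path} is a sequence of inner layers in which every term after the first is the parent of the preceding one.
\end{definition}

\begin{proposition}\label{prop:structure}
The set $S$ can be split into two parts so that each part $S'$ carries a layer system with the following properties.
\begin{enumerate}
\item[(L1)] Every point has at most $t^{O(1)}$ neighbors of its own rank.
\item[(L2)] Intersecting inner layers have the same parent, so the classes are disjoint. Every inner layer is the intersection of its class with a homothet.
\item[(L3)] If $Z$ is a slice, and each $q\in Z$ lies in an inner layer containing no other point of $Z$, then $|Z|=O(1)$.
\item[(L4)] For every light homothet $Q$, the set $Q\cap S'$ is the union of $O(1)$ slices and the terms of $O(1)$ paths.
\end{enumerate}
\end{proposition}

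We first deduce Theorem~\ref{thm:disc}, then prove the proposition, and end the section with the constructions for Theorem~\ref{thm:sharp}.

\subsection{Proof of Theorem~\ref{thm:disc}}

We color the two parts separately. Let $S'$ be one of them, and put $D=\log^{3/2}t$.

\paragraph{The initial coloring.}
By (L1) and Lemma~\ref{lem:blocks}, partition the points of each rank into blocks of size $t^{O(1)}$. A \emph{cell} is the intersection of a block with a class, or with the set of points that lie in no class. A slice meets $O(1)$ classes, as we see by applying (L3) to one point from each. Hence it meets $O(1)$ cells.

Color each cell by Lemma~\ref{lem:Nik}, and call the result $\chi_0$. Then $|\chi_0(Q\cap X)|=O(D)$ for every cell $X$ and every homothet $Q$. By (L2), $|\chi_0(A)|=O(D)$ for every inner layer $A$.

\paragraph{Recoloring.}
In terms of the final coloring $\chi$, define the \emph{height} of a slice $A$ by
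\[
h(A)=\chi(A)+h(A^+)\quad\text{if $A$ is an inner layer,}\qquad h(A)=0\quad\text{otherwise.}
\]
Points in no class keep their colors. We process the classes in decreasing order of rank. When we reach a class $K$ with parent $B$, the height $h(B)$ is already determined. If $h(B)\ge0$, change from $+1$ to $-1$ an inclusion-minimal set of points of $K$ such that afterwards $\chi(A)\le0$ for every inner layer $A\subseteq K$. If $h(B)<0$, do the same with the signs reversed. Let $F$ be the set of all recolored points.

\begin{lemma}\label{lem:flips}
Every slice contains $O(D)$ points of $F$, and all heights are $O(D)$ in absolute value.
\end{lemma}

\begin{proof}
By minimality, each $q\in F$ lies in an inner layer $A_q$ with $|\chi(A_q)|\le1$. All changes within a class have the same sign, so $2|A_q\cap F|=|\chi_0(A_q)-\chi(A_q)|=O(D)$. Given a slice $Z$, define a digraph on $Z\cap F$ with an arc from $q$ to every other vertex in $A_q$. Its out-degrees are $O(D)$, and by (L3) its independent sets have size $O(1)$. Thus $|Z\cap F|=O(D)$.

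It follows that $|\chi(A)|=O(D)$ for every inner layer $A$. By construction $\chi(A)h(A^+)\le0$, so $|h(A)|\le\max\{|\chi(A)|,|h(A^+)|\}$. Downward induction on the rank bounds the heights.
\end{proof}

\paragraph{The estimate.}
Let $Q$ be any homothet, and put $R=Q\cap S'$. By Lemma~\ref{lem:cover} and (L4), $R$ is the union of at most $M$ slices, which we call \emph{extra}, and the terms of at most $M$ paths, where $M=O(1+|Q\cap S|/t)$.

Let $\mathcal A$ be the set of inner layers on these paths. All but at most $M$ of its members are parents of members of $\mathcal A$. So its members have at least $|\mathcal A|-M$ distinct parents, and at most $2M$ of them share their parent with another member. Call $A\in\mathcal A$ \emph{plain} if no other member has the same parent and the class of $A$ meets no extra slice. As each slice meets $O(1)$ classes, only $O(M)$ members are not plain.

The class of a plain layer $A$ meets $R$ exactly in $A$. Therefore $R$ is the disjoint union of the plain layers and a set $R_1$ that is the intersection of $Q$ with a union of cells. The set $R_1$ is covered by $O(M)$ slices, so it meets $O(M)$ cells and contains $O(MD)$ points of $F$. Hence $|\chi(R_1)|=O(MD)$. For the rest of $R$ we have
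\[
\sum_{A\text{ plain}}\chi(A)=\sum_{A\text{ plain}}h(A)-\sum_{A\text{ plain}}h(A^+).
\]
The parents in the last sum are distinct, and all but $O(M)$ plain layers occur among them. So all but $O(M)$ terms on the right cancel. By Lemma~\ref{lem:flips}, $|\chi(R)|=O(MD)$. Adding the estimates for the two parts gives the bound of Theorem~\ref{thm:disc}. The running time is checked at the end of Section~\ref{sec:chains}.\qed

\subsection{Ranking the points}

We now begin the proof of Proposition~\ref{prop:structure}. The ranks will ensure that no point is in an exceptional position with respect to nearby points of much higher rank. The treatment of pairs with a common neighbor is inspired by fraternal augmentations of sparse graphs~\cite{NO}.

Fix an integer $u=O(t)$ with $u\ge t+|E(p)|$ for all $p$. For $p,p'\in S$, possibly equal, let $E(p,p')$ consist of the following points.
\begin{enumerate}
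\item[(E1)] The points of $E(p)$.
\item[(E2)] For all $\sigma\in\Sigma(p)$, $\sigma'\in\Sigma(p')$ and $l$, the $2u$ points of $S\cap\sigma\cap\sigma'$ with the smallest values of $f_l$ (all of them, if there are fewer).
\item[(E3)] For all $\sigma\in\Sigma(p)$ and $i$, every $q\in S\cap\sigma$ with $p'\not\le_iq$ for which some translate of $W_i$ contains $p'$ and $q$, and contains at most $u$ points of $S\cap\sigma$.
\end{enumerate}
Then $|E(p,p')|=O(t)$. Indeed, fix $\sigma$ and $i$ in (E3), and consider the points $q$ with $f_i(q)<f_i(p')$. The wedge belonging to the one with the largest $f_{i+1}$ contains them all, so there are at most $u$ of them. The same holds for the points with $f_{i+1}(q)<f_{i+1}(p')$.

A \emph{pattern} is a pair $(B,Y)$ of subsets of $S$ of one of three kinds.
\begin{enumerate}
\item[(P1)] $B=\{p,p'\}$ and $Y=\{q,z\}$, where $q$ is a common neighbor of $p$ and $p'$, and $z\in E(p,p')$. We allow $p=p'$ and $q=z$.
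\item[(P2)] $B$ consists of three points of a light homothet, and $Y=\{z\}$, where $z$ lies in every homothet containing $B$.
\item[(P3)] $(B,Y)$ is a tripod.
\end{enumerate}

\begin{lemma}\label{lem:patterns}
There is $1\le\Delta\le t^{O(1)}$ such that, for every $A\subseteq S$, any family of patterns $(B,Y)$ with $B\subseteq A$ and with pairwise disjoint sets $Y$ has at most $\Delta|A|$ members.
\end{lemma}

\begin{proof}
Discard the at most $|A|$ members whose $Y$ meets $A$. Tripods are counted by Lemma~\ref{lem:sparse}(c). In (P1) and (P2), each $B$ occurs $O(t)$ times, because it allows only $O(t)$ choices of $z$. In (P1) there are at most $(2d+1)|A|$ different sets $B$, by Lemma~\ref{lem:sparse}(a) and (b). In (P2) the sets $B$ are triangles of the $2d$-degenerate graph $G[A]$, so there are $O(d^2|A|)$ of them.
\end{proof}

Given ranks $\ell\colon S\to\mathbb Z$, write $q\prec p$ if $\ell(q)\le\ell(p)-2$. A pattern $(B,Y)$ is \emph{bad} if $q\prec p$ for all $q\in Y$ and $p\in B$.

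\begin{lemma}\label{lem:ranks}
There are ranks for which no pattern is bad and every point has at most $T=32d\Delta$ neighbors of its own rank.
\end{lemma}

\begin{proof}
Start with all ranks zero, and apply the following rules while possible. If a point has more than $T$ neighbors of its own rank, raise its rank by one. If a pattern $(B,Y)$ is bad, raise all points of $Y$ to rank $\min_{p\in B}\ell(p)-1$.

Consider any moment of this process. Let $A_s$ be the set of points of rank at least $s$, and let $s\ge1$. A point raised to rank $s$ by the first rule has more than $T$ neighbors in $A_{s-1}$. There are at most $2d|A_{s-1}|/T$ such points. The patterns used to raise points to rank $s$ have $B\subseteq A_{s+1}$ and pairwise disjoint sets $Y$, so they account for at most $3\Delta|A_{s+1}|$ points. Adding the points of $A_{s+1}$, we get
\[
|A_s|\le\frac{|A_{s-1}|}{16\Delta}+4\Delta|A_{s+1}| .
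\]
Since $A_s$ is empty for large $s$, downward induction gives $|A_s|\le|A_{s-1}|/(8\Delta)$ for all $s\ge1$. So no rank ever exceeds $\log|S|$, and the process stops after at most $|S|\log|S|$ steps.
\end{proof}

Fix these ranks. The absence of bad patterns of kind (P1) says the following.
\begin{enumerate}
\item[(R)] If $p$ and $p'$ have a common neighbor $q\prec p,p'$, then $E(p,p')$ contains no point $z\prec p,p'$.
\end{enumerate}
The two parts in Proposition~\ref{prop:structure} are the points of even rank and the points of odd rank. Let $S'$ be one of them. Then (L1) holds, and for $p,q\in S'$ the relation $q\prec p$ just means $\ell(q)<\ell(p)$.

\subsection{Chains and their layers}\label{sec:chains}

Let $Q$ be a light homothet, let $p\in Q\cap S'$, and let $\sigma\in\Sigma(p)$ and $i$ satisfy~\eqref{eq:window}. If the set
\[
\Gamma=\{q\in S'\cap\sigma\cap Q: q\prec p\}
\]
is nonempty, we call it the \emph{chain} with data $(p,Q,\sigma,i)$. It has \emph{base} $p$, \emph{type} $i$ and \emph{wedge} $W=W_i(Q)$. By~\eqref{eq:window}, $|S\cap\sigma\cap W|\le u$. By (R) with $p'=p$ and (E1),
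\begin{equation}\label{eq:chain}
\Gamma=\{q\in S'\cap\sigma\cap W: q\prec p\}.
\end{equation}
For the same reason, Lemma~\ref{lem:windows} shows that every $q\in Q\cap S'$ with $q\prec p$ lies in a chain with base $p$ and homothet $Q$.

\begin{lemma}\label{lem:chains}
Let $\Gamma$ and $\Gamma'$ be chains, possibly the same, with data $(p,Q,\sigma,i)$ and $(p',Q',\sigma',j)$ and with wedges $W$ and $W'$. Let $q\in\Gamma\cap\Gamma'$.
\begin{enumerate}
\item[(a)] Let $b\in S\cap W$ and $q\prec b$. If $p$ and $b$ have a common neighbor $w\prec p,b$, then $b\le_iq$. In particular, $b\le_iq$ whenever $b\in S\cap Q$ and $q\prec b$.
\item[(b)] Every $z\in W$ with $q\le_iz$ lies in $\sigma\cap\sigma'$.
\item[(c)] If some $b\in S\cap Q\cap Q'$ satisfies $q\prec b$, then $i=j$.
\item[(d)] If each of the two chains contains a point of lower rank than $q$, then $i=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
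(a) By (R), $q\notin E(p,b)$, and (E3) gives $b\le_iq$. If $b\in Q$, we can take $w=q$.

(b) By (R), $q\notin E(p,p')$. So by (E2), for each $l$ at least $2u$ points of $S\cap\sigma\cap\sigma'$ have a smaller value of $f_l$ than $q$. At most $u$ of them lie in $W$. Taking $l=i$ and $l=i+1$, we find points $a,b\in\sigma\cap\sigma'$ as in Lemma~\ref{lem:wedges}(a). Apply that lemma to the homothets $\sigma$ and $\sigma'$.

For (c) and (d), suppose that $i\ne j$. Then $W_i\cap W_j=\{0\}$. Otherwise Lemma~\ref{lem:wedges}(b) gives $\{f_l\le f_l(q)\}\subseteq W\cup W'$ for some $l$. This half-plane contains more than $2u$ points of $S\cap\sigma\cap\sigma'$, whereas $W\cup W'$ contains at most $2u$.

In (c), part (a) gives $0\ne b-q\in W_i\cap W_j$, a contradiction.

In (d), take $z\in\Gamma$ and $z'\in\Gamma'$ with $z,z'\prec q$. By (a), $q-z\in W_i$ and $z'-q\in-W_j$. So $z'-z\in W_i\cup(-W_j)$ by Lemma~\ref{lem:wedges}(c). By symmetry we may assume $z'-z\in W_i$, and then $z'\in W$. Part (b), with the chains interchanged, gives $z'\in\sigma$. Thus $z'\in\Gamma$ by~\eqref{eq:chain}. Now (a) gives $0\ne q-z'\in W_i\cap W_j$, again a contradiction.
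\end{proof}

Partition each chain into \emph{layers} according to rank. A layer $A$ of $\Gamma$ is an \emph{inner layer} if $\Gamma$ has at least one layer of lower rank and at least two of higher rank. Its \emph{parent} $A^+$ is the next higher layer of $\Gamma$. The following lemma shows, in particular, that $A^+$ depends only on the set $A$.

\begin{lemma}
Property (L2) holds.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be inner layers of $\Gamma$ and $\Gamma'$. We use the notation and parts (a)--(d) of Lemma~\ref{lem:chains}.

Suppose that $q\in A\cap A'$. By (d) the chains have the same type $i$. Assume that the rank of $A^+$ is at most that of $A'^+$. Choose $b\in\Gamma'$ of higher rank than $A'^+$, and let $a\in A^+$. By (a) we have $a\le_iq$ and $b\le_iq$, so $a\in W'$ and $b\in W$. Moreover $a\prec b$, and $q\prec p,b$ is a common neighbor of $p$ and $b$. So (a), applied to $a\in\Gamma$, gives $b\le_ia$. Then (b), applied to $b\in\Gamma'$, gives $a\in\sigma'$. By~\eqref{eq:chain}, $a\in\Gamma'$.

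Thus $A^+\subseteq\Gamma'$. Its rank is larger than that of $A'$ and at most that of $A'^+$, so $A^+\subseteq A'^+$. The two parents therefore have equal ranks, and the reverse inclusion follows by symmetry.

Next suppose that $A'$ has the same rank and parent as $A$, and let $z\in A'\cap Q$. A point $b$ of the common parent lies in both chains, so by (d) they have the same type $i$. Then $b\le_iz$ by (a), and $z\in\sigma$ by (b). Hence $z\in A$. This shows that $A$ is the intersection of its class with $Q$.
\end{proof}

\begin{lemma}
Property (L3) holds.
\end{lemma}

\begin{proof}
Let $Q^*$ be a light homothet containing $Z$. For $q\in Z$, let $A_q$ be an inner layer of a chain $\Gamma_q$ such that $A_q\cap Z=\{q\}$. At the cost of a factor $n$ in $|Z|$, assume that all these chains have the same type $i$. Denote their data by $(p_q,Q_q,\sigma_q,i)$ and their wedges by $V_q$. Choose $z_q,b_q\in\Gamma_q$ with $z_q\prec q\prec b_q$. By Lemma~\ref{lem:chains}(a), $b_q\le_iq\le_iz_q$. Call $q,q'\in Z$ \emph{separated} if $q'\notin V_q$ and $q\notin V_{q'}$.

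\medskip\noindent\textbf{Claim 1.} \emph{No three points of $Z$ are pairwise separated.}

Three such points are pairwise incomparable in $\le_i$. So they can be listed as $a,q,b$ with $f_i$ increasing and $f_{i+1}$ decreasing. By Lemma~\ref{lem:wedges}(a) with $W=V_q$, the pair $(\{a,q,b\},\{z_q\})$ is a bad pattern of kind (P2).

\medskip\noindent\textbf{Claim 2.} \emph{Let $q,q'\in Z$ be distinct. If $q'$ lies in a chain of type $i$ whose homothet contains $q$, then $q'\notin V_q$.}

Let $p$ be the base of this chain. Its wedge contains $q$, and hence $b_q$. Also, $q\prec p,b_q$ is a common neighbor of $p$ and $b_q$. So $b_q\le_iq'$ by Lemma~\ref{lem:chains}(a). If $q'\in V_q$, then Lemma~\ref{lem:chains}(b), applied to $b_q\in\Gamma_q$, gives $q'\in\sigma_q$. By~\eqref{eq:chain} we get $q'\in A_q$, a contradiction.

\medskip\noindent\textbf{Claim 3.} \emph{At most two points $q\in Z$ have $p_q\in Q^*$.}

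Each such $q$ lies in a chain with base $p_q$ and homothet $Q^*$. This chain has type $i$ by Lemma~\ref{lem:chains}(c). By Claim 2 these points are pairwise separated, and Claim 1 applies.

\medskip\noindent\textbf{Claim 4.} \emph{If $p\in S'$ has higher rank than $Z$, then $p\in Q_q$ for at most $2|\Sigma(p)|$ points $q\in Z$.}

Each such $q$ lies in a chain $\Gamma^*_q$ with base $p$ and homothet $Q_q$. By Lemma~\ref{lem:chains}(c) it has type $i$, so its wedge is $V_q$. Suppose that $q\ne q'$ and that $\Gamma^*_q$ and $\Gamma^*_{q'}$ have the same window. If $q'\in V_q$, then $q'\in\Gamma^*_q$ by~\eqref{eq:chain}, contradicting Claim 2. By symmetry, $q$ and $q'$ are separated. So by Claim 1 each window is used at most twice.

\medskip
Finally, define a digraph on $Z$ with an arc from $q$ to $q'\ne q$ if $p_q\in Q_{q'}$. By Claim 4 its out-degrees are $O(1)$. If $|Z|$ exceeds a suitable constant, there is an independent set of size five. By Claim 3, it contains a triple $Y$ with $p_q\notin Q^*$ for all $q\in Y$. Then $(\{p_q:q\in Y\},Y)$ is a bad tripod, contrary to Lemma~\ref{lem:ranks}.
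\end{proof}

To prove (L4), let $p$ be a point of maximum rank in $Q\cap S'$. The points of $Q\cap S'$ of that rank form a slice. The others form the union of the $O(1)$ chains with base $p$ and homothet $Q$. Each chain consists of at most three slices and the terms of at most one path. This completes the proof of Proposition~\ref{prop:structure}.\qed

\paragraph{Running time.}
There are polynomially many traces, and they can be listed from a plane arrangement in the three-dimensional space of homothets. The proof needs only one light homothet for each trace of size at most $t$. So there are polynomially many patterns, chains and layers. The ranking process takes at most $|S|\log|S|$ steps. For fixed $t$, the blocks come from graphs of bounded degree and treewidth, and the cells have bounded size and can be colored by exhaustive search. The minimal sets in the recoloring step are found greedily.

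\subsection{Proof of Theorem~\ref{thm:sharp}}

When $P$ is a polygon, the intersection of a finite set with a translate of $W_i$ is a trace: take a large homothet with a vertex at the apex. In (ii) and (iii) we use the following observation from~\cite{PTT}. In a $2$-colored rooted tree, either the children of some non-leaf vertex all have one color, or some root-to-leaf path is monochromatic.

\paragraph{Part (i).}
Wei~\cite[Theorem 1.1]{Wei} proved that there is $c>0$ such that, for every $m$, some $m$-point set $X$ has the following property. For every $\chi\colon X\to\{-1,1\}$, some lower-left quadrant $W$ satisfies $|\chi(W\cap X)|\ge c\log^{3/2}m$.

Take $m=m_P(2,\eps)\ge2$, and apply a linear map that turns these quadrants into the translates of $W_1$. Add a set $X_0$ of $m$ points on which $f_1$ and $f_2$ are smaller than anywhere on $X$. Then $X_0$ is a trace, and so is $X_0\cup(W\cap X)$ for every translate $W$ of $W_1$. These traces have between $m$ and $2m$ points. If they are all $\eps$-balanced, then $|\chi(W\cap X)|\le3\eps m$ for all $W$. Hence $3\eps m\ge c\log^{3/2}m$, which gives $m=\Omega(\eps^{-1}\log^{3/2}(1/\eps))$. The upper bound is Theorem~\ref{thm:main}.

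\paragraph{Part (ii).}
Put the origin in the interior of $P$, and let $\gamma$ be the gauge function of $P$. At a boundary point $x$ with a unique supporting line, $\gamma$ is differentiable, and its gradient $y$ satisfies $\langle y,x\rangle=1$. Such points are dense in the boundary. Since $P$ is not a polygon, infinitely many gradients occur. They are in strictly convex position, because $\langle y',x\rangle<1$ for every other gradient $y'$.

Consider the complete $m$-ary tree with $m$ levels. We order its vertices as in~\cite{AKP,DP}. For a vertex $v$ with children $c_1,\dots,c_m$, define the list
\[
L(v)=c_1,\dots,c_m,L(c_m),\dots,L(c_1),
\]
and let $L(v)$ be empty for a leaf. The whole order consists of the root followed by its list. Assign to each vertex $v$ a pair $(x_v,y_v)$ as above, so that the points $y_v$ appear in this order around a convex polygon.

Given reals $\tau_v$ and a small $\eta>0$, place $v$ at $p_v=(1+\eta\tau_v)x_v$. We have
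\[
\gamma(p_v-\eta w)=1+\eta(\tau_v-\langle y_v,w\rangle)+o(\eta).
\]
Let $\phi(y)=\lambda+\langle y,w\rangle$. For small $\eta$, the homothet $(1+\eta\lambda)P+\eta w$ contains $p_v$ if $\phi(y_v)>\tau_v$ and misses it if $\phi(y_v)<\tau_v$. So it suffices to choose the $\tau_v$ such that every set of siblings and every root-to-leaf path is cut out in this strict sense by an affine function.

Siblings are consecutive, so a steep affine function cuts them out for any choice of the $\tau_v$. For the paths we use induction on the number of levels; one level is trivial. Let $T_1,\dots,T_m$ be the subtrees at the children of the root. Each inherits an order of the same form, so each has suitable values and functions by induction. For $a\ge2$, the vertices of $T_a\cup\dots\cup T_m$ are consecutive. So there is an affine function $\psi_a$ that is positive at their points $y_v$ and negative at the others. Put $\Psi_a=\psi_2+\dots+\psi_a$, with $\Psi_1=0$. On $T_a$ we have $\Psi_a>\Psi_b$ for all $b\ne a$.

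For a large $\Lambda$ and every $a$, add $\Lambda\Psi_a$ to the functions of $T_a$, and add $\Lambda\Psi_a(y_v)$ to $\tau_v$ for $v\in T_a$. Each function still cuts out its path, and it now excludes the other subtrees. Giving the root a very negative value adds it to all paths. This completes the induction. Every $2$-coloring of the resulting point set has a monochromatic trace with $m$ points.

\paragraph{Part (iii).}
Let the given side be horizontal and at the bottom of $P$. The top of $P$ is then a single vertex. After a linear map that preserves the horizontal direction, its wedge is $W=\{y\le-|x|\}$.

We construct rooted trees $X_1,X_2,\dots$ whose vertices are points, with the root as the unique lowest point. Let $X_1$ be a single point. Given $X_j$, choose $K$ so large that
\[
g(K|X_j|)+g(K|X_j|-K)<K .
\]
Let $U$ be the union of $K$ horizontal translates of $X_j$. Place them so far apart that the homothets chosen earlier for one copy, and the wedges $v+W$ with $v$ in that copy, miss all other copies. Choose two large homothets whose traces on $U$ are $U$ itself and $U$ without the $K$ roots. To obtain $X_{j+1}$, add a new root whose children are these $K$ roots. Place it so far below that it lies outside all chosen homothets and inside $v+W$ for every $v\in U$.

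Choose $m$ with $g(m)<m$, and suppose that $X_m$ has a coloring as in the statement. Each set of siblings is the difference of two chosen traces. By the choice of $K$, it is not monochromatic. So some root-to-leaf path is monochromatic. If its leaf is $v$, this path equals $(v+W)\cap X_m$. It is therefore a monochromatic trace with $m$ points, contradicting $g(m)<m$.\qed

\section{Discussion}\label{sec:discussion}

By Theorems~\ref{thm:main} and~\ref{thm:sharp}, Problem~\ref{prob}(i) has a positive answer exactly for polygons, and for each polygon the order of $m_P(2,\eps)$ is determined. Our constants are large and have not been computed. In particular, we do not lower the numerical value $215$ of~\cite{AKV}. The factor $k$ in Theorem~\ref{thm:main} is clearly needed, but we have not shown that the bound is tight in $k$ and $\eps$ jointly.

Theorem~\ref{thm:sharp}(iii) shows that in general the coloring has to depend on $\eps$. The construction needs a side without a parallel partner, so it leaves the following question open.

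\begin{problem}
Is there a function $g(N)=o(N)$ such that every finite planar set has a $2$-coloring in which, for all $N$, every axis-parallel square with $N$ points has discrepancy at most $g(N)$? Can $g$ be polylogarithmic?
\end{problem}

\begin{thebibliography}{99}\small

\bibitem{AKP} E.~Ackerman, B.~Keszegh, and D.~P\'alv\"olgyi. Coloring hypergraphs defined by stabbed pseudo-disks and ABAB-free hypergraphs. \emph{SIAM J. Discrete Math.} 34, 2020.

\bibitem{AKV} E.~Ackerman, B.~Keszegh, and M.~Vizer. Coloring points with respect to squares. \emph{Discrete Comput. Geom.} 58, 2017. arXiv:1512.01953.

\bibitem{ADOV} N.~Alon, G.~Ding, B.~Oporowski, and D.~Vertigan. Partitioning into graphs with only small components. \emph{J. Combin. Theory Ser. B} 87, 2003.

\bibitem{CS} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4, 1989.

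\bibitem{survey} G.~Dam\'asdi, B.~Keszegh, J.~Pach, D.~P\'alv\"olgyi, and G.~T\'oth. Coloring geometric hypergraphs: a survey. arXiv:2512.09509, 2025.

\bibitem{DP} G.~Dam\'asdi and D.~P\'alv\"olgyi. Realizing an $m$-uniform four-chromatic hypergraph with disks. \emph{Combinatorica} 42, 2022. arXiv:2011.12187.

\bibitem{DS} B.~Doerr and A.~Srivastav. Multicolour discrepancies. \emph{Combin. Probab. Comput.} 12, 2003.

\bibitem{Ezra} E.~Ezra. A size-sensitive discrepancy bound for set systems of bounded primal shatter dimension. \emph{SIAM J. Comput.} 45, 2016. arXiv:1307.8139.

\bibitem{KPoct} B.~Keszegh and D.~P\'alv\"olgyi. Octants are cover-decomposable. \emph{Discrete Comput. Geom.} 47, 2012.

\bibitem{KPself} B.~Keszegh and D.~P\'alv\"olgyi. Convex polygons are self-coverable. \emph{Discrete Comput. Geom.} 51, 2014. arXiv:1307.2411.

\bibitem{KPmore} B.~Keszegh and D.~P\'alv\"olgyi. More on decomposing coverings by octants. \emph{J. Comput. Geom.} 6, 2015. arXiv:1503.01669.

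\bibitem{KPabstract} B.~Keszegh and D.~P\'alv\"olgyi. An abstract approach to polychromatic coloring: shallow hitting sets in ABA-free hypergraphs and pseudohalfplanes. \emph{J. Comput. Geom.} 10, 2019. arXiv:1410.0258.

\bibitem{KPproper} B.~Keszegh and D.~P\'alv\"olgyi. Proper coloring of geometric hypergraphs. \emph{Discrete Comput. Geom.} 62, 2019. arXiv:1612.02158.

\bibitem{LSV} L.~Lov\'asz, J.~Spencer, and K.~Vesztergombi. Discrepancy of set-systems and matrices. \emph{European J. Combin.} 7, 1986.

\bibitem{MSW} J.~Matou\v{s}ek, R.~Seidel, and E.~Welzl. How to net a lot with little: small $\eps$-nets for disks and halfspaces. In \emph{Proc. SoCG}, 1990.

\bibitem{NO} J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez. \emph{Sparsity: Graphs, Structures, and Algorithms}. Springer, 2012.

\bibitem{Nik} A.~Nikolov. Tighter bounds for the discrepancy of boxes and polytopes. \emph{Mathematika} 63, 2017. arXiv:1701.05532.

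\bibitem{Pach} J.~Pach. Covering the plane with convex polygons. \emph{Discrete Comput. Geom.} 1, 1986.

\bibitem{PTT} J.~Pach, G.~Tardos, and G.~T\'oth. Indecomposable coverings. \emph{Canad. Math. Bull.} 52, 2009.

\bibitem{PT} D.~P\'alv\"olgyi and G.~T\'oth. Convex polygons are cover-decomposable. \emph{Discrete Comput. Geom.} 43, 2010.

\bibitem{PU} T.~Planken and T.~Ueckerdt. Polychromatic colorings of geometric hypergraphs via shallow hitting sets. arXiv:2310.19982, 2023.

\bibitem{PR} E.~Pyrga and S.~Ray. New existence proofs for $\eps$-nets. In \emph{Proc. SoCG}, 2008.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors. III. Planar tree-width. \emph{J. Combin. Theory Ser. B} 36, 1984.

\bibitem{Wei} Z.~Wei. Tight bounds for Tusn\'ady's problem in the plane. arXiv:2610.08130, 2026.

\end{thebibliography}

\end{document}
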